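# Rectifiability under measure contraction: a variational approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every non-collapsed $\mathsf{MCP}(K,N)$ space, and hence every non-collapsed $\mathsf{CD}(K,N)$ space, is rectifiable and has a unique normed tangent space at almost every point. Nothing is assumed about branching, tangent cones or linearity of the heat flow. More generally, if an $\mathsf{MCP}(K,N)$ space has positive $N$-dimensional Hausdorff measure, then $N$ is an integer and the space is $N$-rectifiable. The proof compares the differentials of the costs of reaching distant points with the volume of geodesic homotheties.

## 1. Introduction

The measure contraction property $\mathsf{MCP}(K,N)$ is a weak synthetic form of the bounds "Ricci curvature at least $K$, dimension at most $N$". It allows Finsler norms and branching geodesics, and it does not imply rectifiability in general. We show that it does when the space is *non-collapsed*, that is, when the reference measure is the Hausdorff measure $\mathcal H^N$.

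We begin with the smooth situation from which the argument comes. Agrachev, Barilari and Rizzi [ABR] study a sub-Riemannian manifold near a point $x$ through the cost
$$c_p(y)=-\tfrac12 d^2(y,p)$$
of reaching another point $p$, regarded as a function of the starting point $y$. Its differential at $x$ is the initial covector of the geodesic to $p$. From its second differential they obtain the rate $t^{\mathcal N}$ at which a set shrinks when it is contracted to $x$ along geodesics. On an equiregular manifold, the *geodesic dimension* $\mathcal N$ exceeds the Hausdorff dimension unless the manifold is Riemannian [ABR, §5.6]. So non-horizontal directions are detected by the failure of contracted sets to fill small balls.

What remains of this in a metric space? We lose the second differential but keep the first. By Cheeger's theorem, at almost every $x$ there is a chart $\phi$ in which almost all the costs $c_p$ are differentiable. Such a chart may crush entire directions. It cannot crush a geodesic from $x$ to $p$, because $c_p$ grows along it at the maximal rate and is, to first order, a linear function of $\phi$. Hence the chart preserves the distance from $x$, to first order, on the contracted sets.

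How large are these sets? By measure contraction, they keep at least a fraction close to $t^N$ of the original volume. If small balls at $x$ have volume asymptotic to a multiple of $r^N$, the contracted sets therefore fill almost all of them. No direction is left for the chart to crush, and rectifiability follows.

The measure contraction property is due to Ohta [O1] and Sturm [S]. Rizzi [Ri] related it to the geodesic dimension in metric measure spaces. Rectifiability is known for Ricci limits [CC] and for $\mathsf{RCD}$ spaces [MN], whose non-collapsed theory is developed in [DG]. These results rest on the splitting theorem, which fails under $\mathsf{MCP}$ [KR].

The closest earlier result is due to Magnabosco and Rossi [MR]. They prove rectifiability of non-collapsed $\mathsf{MCP}(K,N)$ spaces *assuming that tangents are unique almost everywhere*. That assumption makes the tangents Carnot groups [LD]; the non-abelian ones are then excluded, and Bate's criterion [B] applies. The recent failure of the $\mathsf{CD}$ condition on all non-abelian sub-Finsler Carnot groups [SF] serves the same strategy. To our knowledge, the problem without the uniqueness assumption was open, even for $\mathsf{CD}(K,N)$ spaces. Here uniqueness is a conclusion. For related uses of distance functions see [OS, CKS], and for the link between charts and rectifiability see [Ch, BL].

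### 1.1. Structure of the paper

Part I introduces the setting and the geodesic cost, and states the main intermediate result and two corollaries. Part II contains the proofs. Its main tool is Lemma 4.1, on homotheties at points of finite density. Routine verifications are collected in the appendices.

### 1.2. Statements of the main theorems

Let $K\in\mathbb R$ and $N\in(1,\infty)$, and let $(X,d,\mathfrak m)$ satisfy $\mathsf{MCP}(K,N)$. The *density*
$$\vartheta(x)=\lim_{r\to0}\frac{\mathfrak m(B(x,r))}{\omega_Nr^N}\in(0,\infty]$$
exists at every point. We call $\mathcal T=\{\vartheta<\infty\}$ the *top stratum*.

**Theorem A** (Section 5). *Assume that $\mathcal H^N(X)>0$. Then $N$ is an integer, and:*

1. *up to an $\mathcal H^N$-null set, $X$ is a countable union of bi-Lipschitz images of compact subsets of $\mathbb R^N$;*
2. *$\mathcal H^N(X\setminus\mathcal T)=0$ and $\mathfrak m|_{\mathcal T}=\vartheta\,\mathcal H^N|_{\mathcal T}$;*
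3. *for $\mathfrak m$-a.e. $x\in\mathcal T$ there is a norm $\|\cdot\|_x$ on $\mathbb R^N$ such that, as $t\to0$,*
$$(X,d/t,t^{-N}\mathfrak m,x)\longrightarrow(\mathbb R^N,\|\cdot\|_x,\vartheta(x)\mathcal H^N_x,0)$$
*in the pointed measured Gromov–Hausdorff sense. Here $\mathcal H^N_x$ is the Hausdorff measure of $\|\cdot\|_x$.*

*In particular, a non-collapsed $\mathsf{MCP}(K,N)$ or $\mathsf{CD}(K,N)$ space is rectifiable and has a unique normed tangent almost everywhere.*

The next result describes the distribution of the initial covectors $\Lambda_x(p)=d_xc_p$. Let $\mathbb B_x$ be the unit ball of $\|\cdot\|_x$. Let $\mathsf L_x$ be the differential of $\frac12\|\cdot\|_x^2$, defined almost everywhere. The function $a$, which equals $1$ if $K\ge0$, is defined in Section 2.1.

**Theorem B** (Section 6). *For $\mathfrak m$-a.e. $x\in\mathcal T$ and every $r>0$,*
$$a(r)\,(\Lambda_x)_*\big(\mathfrak m|_{B(x,r)}\big)\le\vartheta(x)\,(\mathsf L_x)_*\big(\mathcal H^N_x|_{r\mathbb B_x}\big).$$
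*Moreover, for every Borel cone $C\subset(\mathbb R^N)^*$,*
$$\lim_{r\to0}\frac{\mathfrak m\{p\in B(x,r):\Lambda_x(p)\in C\}}{\mathfrak m(B(x,r))}=\frac{\mathcal L^N\{v\in\mathbb B_x:\mathsf L_x(v)\in C\}}{\mathcal L^N(\mathbb B_x)}.$$

**Theorem C** (Section 7). *For every non-integer $N>1$ there is $\varepsilon(N)>0$ such that every $\mathsf{MCP}(K,N)$ space, for any $K$, has Hausdorff dimension at most $N-\varepsilon(N)$.*

### 1.3. The Heisenberg group

The Heisenberg group $\mathbb H=\mathbb C\times\mathbb R$ shows what must be ruled out. It satisfies $\mathsf{MCP}(0,5)$ [J], its balls have volume proportional to $r^4$, and it is not rectifiable. The projection $\phi(w,z)=w$ is a chart, and it crushes the vertical axis.

A minimizing geodesic from the origin, defined on $[0,1]$ and of length at most $1$, satisfies
$$|w(t)|\le t,\qquad |z(t)|\le\pi t^3/6.$$
So the contracted unit ball has volume $O(t^5)$, inside a ball of volume of order $t^4$. It stays close to the horizontal plane, where $\phi$ does preserve the distance from the origin. Here $\vartheta\equiv\infty$. Thus Theorem A has no analogue for spaces of Hausdorff dimension $N-1$.

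# Part I. Statements of the results

## 2. General setting

Throughout, $(X,d)$ is a complete separable geodesic space with more than one point, and $\mathfrak m$ is a Borel measure that is finite and positive on balls. Balls are closed. Geodesics are minimizing, have constant speed and are defined on $[0,1]$. We write $e_t(\gamma)=\gamma(t)$.

Set $\omega_s=\pi^{s/2}/\Gamma(1+s/2)$, and normalize $\mathcal H^s$ in the usual way. On an $n$-dimensional normed space, $\mathcal H^n$ is then the Haar measure giving mass $\omega_n$ to the unit ball [Ki].

### 2.1. Measure contraction

For $K>0$, $\mathsf{MCP}(K,N)$ implies $\mathsf{MCP}(0,N)$ [O1]. So we may take $K=-(N-1)\kappa^2$ with $\kappa\ge0$.

**Definition 2.1** ([O1]). The space satisfies $\mathsf{MCP}(K,N)$ if the following holds for every $x\in X$ and every Borel set $A$ of finite positive measure. There is a measure $\Pi$ on the geodesics starting at $x$ such that $(e_1)_*\Pi=\mathfrak m|_A$ and
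$$(e_t)_*\left(t\Big(\frac{\sinh(t\kappa\ell)}{\sinh(\kappa\ell)}\Big)^{N-1}\Pi\right)\le\mathfrak m,\qquad t\in(0,1].$$
Here $\ell$ is the length of the geodesic, and the quotient is read as $t$ if $\kappa\ell=0$.

Every $\mathsf{CD}(K,N)$ space satisfies $\mathsf{MCP}(K,N)$, with no non-branching assumption [Ra].

Put $a(r)=(\kappa r/\sinh\kappa r)^{N-1}$, with $a\equiv1$ if $\kappa=0$. This function is continuous and non-increasing, and $a(0^+)=1$. We use only the following consequence of Definition 2.1.

**(C)** *For every $x\in X$ and $r>0$ there is a measure $\Pi$ on the geodesics starting at $x$ such that*
$$(e_1)_*\Pi=\mathfrak m|_{B(x,r)},\qquad a(r)\,t^N(e_t)_*\Pi\le\mathfrak m\quad\text{for all }t\in(0,1].$$

All our results hold under (C). This condition gives
$$\mathfrak m(B(x,s))\ge a(r)\,(s/r)^N\,\mathfrak m(B(x,r)),\qquad 0<s\le r. \tag{2.1}$$
So $\mathfrak m$ is doubling on bounded scales, $X$ is proper, and the Lebesgue density theorem holds.

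The *homothety* of a compact set $A$ with center $x$ is the compact set
$$A_{x,t}=\{\gamma(t):\gamma\text{ a geodesic},\ \gamma(0)=x,\ \gamma(1)\in A\}.$$
Restricting $\Pi$ to $e_1^{-1}(A)$, we obtain
$$\mathfrak m(A_{x,t})\ge a(r)\,t^N\,\mathfrak m(A)\qquad\text{if }A\subset B(x,r). \tag{2.2}$$

**Lemma 2.2.**

1. *Condition (C) implies a $(1,q)$-Poincaré inequality on bounded scales for every $q>N$.*
2. *Consider pointed spaces satisfying (C) with the same $\kappa$ and $N$, whose unit balls at the base points have measure bounded above and away from zero. Any sequence of such spaces subconverges, in the pointed measured Gromov–Hausdorff sense, to a space satisfying (C), possibly a point.*

These facts are essentially known [E, O1]. Short proofs are given in Appendix A.

### 2.2. The top stratum

In (2.1), let $s\to0$ and then $r\to0$. This shows that $\vartheta$ exists and is positive, and that
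$$a(r)\,\mathfrak m(B(x,r))\le\vartheta(x)\,\omega_Nr^N. \tag{2.3}$$

We recall the standard density estimates [AT, Theorem 2.4.3] for a Borel set $E$. If $\vartheta\ge\tau$ on $E$, then $\mathfrak m(E)\ge\tau\mathcal H^N(E)$. If $\vartheta\le\tau$ on $E$, then $\mathfrak m(E)\le2^N\tau\mathcal H^N(E)$. They give at once:

**Lemma 2.3.** *The measure $\mathcal H^N$ is $\sigma$-finite, and $\mathcal H^N(X\setminus\mathcal T)=0$. On $\mathcal T$, the measures $\mathfrak m$ and $\mathcal H^N$ have the same null sets.*

### 2.3. Charts

For a function $f$, set
$$\operatorname{Lip}f(x)=\limsup_{y\to x}\frac{|f(y)-f(x)|}{d(x,y)}.$$
A *chart* $(U,\phi)$ consists of a Borel set $U$ and a Lipschitz map $\phi:X\to\mathbb R^k$ with the following property. For every Lipschitz function $f$ and $\mathfrak m$-a.e. $x\in U$, there is a unique $d_xf\in(\mathbb R^k)^*$ such that
$$f(y)-f(x)=\langle d_xf,\phi(y)-\phi(x)\rangle+o(d(x,y)).$$
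We rely on two published theorems.

**Theorem 2.4** (Cheeger [Ch]). *A complete metric measure space that is doubling and supports a $(1,q)$-Poincaré inequality, both on bounded scales, is covered up to a null set by countably many charts.*

**Theorem 2.5** (De Philippis, Marchese and Rindler [DMR]). *If a complete separable metric measure space is covered up to a null set by countably many charts, then $\phi_*(\mathfrak m|_U)\ll\mathcal L^k$ for each chart.*

Both apply to $X$ by (2.1) and Lemma 2.2. Fix a chart. By uniqueness of the differential of the zero function,
$$\|\xi\|_x^*=\operatorname{Lip}\langle\xi,\phi\rangle(x)$$
is a norm on $(\mathbb R^k)^*$ for a.e. $x\in U$. We remove the exceptional points from $U$ and denote the dual norm on $\mathbb R^k$ by $\|\cdot\|_x$. If $f$ is differentiable at $x$, then $\|d_xf\|_x^*=\operatorname{Lip}f(x)$.

## 3. Geodesic cost and its differential

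### 3.1. Initial covectors

Following [ABR], we define the *geodesic cost* of $p\in X$ as $c_p=-\frac12d^2(\cdot,p)$. When $c_p$ is differentiable at $x\in U$, we call $\Lambda_x(p)=d_xc_p$ the *initial covector* of $p$. It does not depend on a choice of geodesic, so branching causes no difficulty.

**Lemma 3.1.** *The map $(x,p)\mapsto\Lambda_x(p)$ is Borel on a Borel domain. For $\mathfrak m$-a.e. $x\in U$, it is defined for $\mathfrak m$-a.e. $p$, and $\|\Lambda_x(p)\|^*_x=d(x,p)$.*

The proof is in Appendix B. The central step of the paper is that, on the top stratum, a chart loses no distance.

**Proposition 3.2.** *For $\mathfrak m$-a.e. $x\in U\cap\mathcal T$,*
$$\lim_{y\to x}\frac{\|\phi(y)-\phi(x)\|_x}{d(x,y)}=1. \tag{3.1}$$

The proof is postponed to Section 4.

### 3.2. Two consequences

**Corollary 3.3.** *Up to an $\mathfrak m$-null set, $\mathcal T$ is a countable union of compact sets, on each of which some map $(d(\cdot,p_1),\dots,d(\cdot,p_N))$ is bi-Lipschitz.*

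**Corollary 3.4.** *Let $(X_j,d_j,\mathcal H^N,x_j)$ be $\mathsf{MCP}(K,N)$ spaces with $\inf_j\mathcal H^N(B(x_j,1))>0$. Then a subsequence converges to an $N$-rectifiable space, whose limit measure is $\vartheta\,\mathcal H^N$ with $0<\vartheta\le1$.*

Corollary 3.4 applies to complete reversible Finsler $N$-manifolds with $\mathrm{Ric}\ge K$ whose Hausdorff measure has vanishing $S$-curvature, for example Berwald manifolds [O2]. It requires no uniform convexity or smoothness of the norms.

### 3.3. On the role of non-collapsing

**Example 3.5.** In a metric space, equality of the exponents in the volumes of balls and of their homotheties is not enough for rectifiability. Give $\mathbb H\times\mathbb R$ the distance $\max(d_{\mathbb H},|\cdot|)$. Products of geodesics are geodesics, so this space satisfies $\mathsf{MCP}(0,6)$. It has Hausdorff dimension $5$ and is not rectifiable.

Nevertheless, the homothety of the unit ball at time $t$ contains
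$$\{(q,s):d_{\mathbb H}(0,q)\le|s|\le t\},$$
which is one fifth of the ball of radius $t$. Our proof needs this fraction to approach $1$.

**Remark 3.6.** We do not treat the collapsed part $X\setminus\mathcal T$, so the rectifiability of arbitrary $\mathsf{CD}(K,N)$ spaces is not settled here. For a general reference measure, we do not claim that $\vartheta$ is constant on $\mathcal T$. The constant in Theorem C is not explicit.

# Part II. Technical tools and proofs

## 4. Homotheties at points of finite density

### 4.1. A filling lemma

Near a point of $\mathcal T$, every point lies almost on a geodesic to a distant target. We may also discard a small set of targets.

**Lemma 4.1.** *Let $x\in\mathcal T$ and $\varepsilon\in(0,1)$. Let $G_1\subset G_2\subset\cdots$ be closed sets whose union has full measure. Then there is $j$ such that, for every $y\ne x$ sufficiently close to $x$, some $p\in G_j$ satisfies*
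$$d(x,p)-d(y,p)\ge(1-2\varepsilon)\,d(x,y). \tag{4.1}$$

*Proof.* Put $\Theta=\omega_N\vartheta(x)$. Choose $\eta\in(0,1/4)$ with
$$4\eta<a(2)\,(\varepsilon/4)^N(1-\eta). \tag{4.2}$$
Choose $r\le1$ so small that $a(r)\ge1-\eta$ and
$$|\mathfrak m(B(x,s))-\Theta s^N|\le\eta\,\Theta s^N\qquad\text{for }0<s\le r.$$
Then choose $j$ such that the compact set $A=G_j\cap B(x,r)$ has measure at least $(1-2\eta)\Theta r^N$.

Let $0<d(x,y)\le r/2$, and set $s=2d(x,y)$ and $t=s/r$. We have $A_{x,t}\subset B(x,s)$, and (2.2) gives $\mathfrak m(A_{x,t})\ge(1-3\eta)\Theta s^N$. Therefore
$$\mathfrak m\big(B(x,s)\setminus A_{x,t}\big)\le4\eta\,\Theta s^N. \tag{4.3}$$

Now $B(y,\varepsilon s/2)\subset B(x,s)\subset B(y,2s)$. By (2.1),
$$\mathfrak m(B(y,\varepsilon s/2))\ge a(2)\,(\varepsilon/4)^N(1-\eta)\,\Theta s^N.$$
In view of (4.2) and (4.3), the ball $B(y,\varepsilon s/2)$ contains a point $z\in A_{x,t}$.

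This point lies on a geodesic from $x$ to some $p\in A$, and $d(y,z)\le\varepsilon d(x,y)$. Hence
$$d(x,p)-d(y,p)\ge d(x,p)-d(z,p)-d(y,z)=d(x,z)-d(y,z)\ge(1-2\varepsilon)\,d(x,y).\qquad\square$$

### 4.2. Proof of Proposition 3.2

We first prove the upper bound, which holds at every $x\in U$. Let $v$ be a limit point of $(\phi(y)-\phi(x))/d(x,y)$ as $y\to x$. Then $|\langle\xi,v\rangle|\le\|\xi\|^*_x$ for every $\xi$, so $\|v\|_x\le1$. Since $\phi$ is Lipschitz, the upper limit in (3.1) is at most $1$.

For the lower bound, let $x\in U\cap\mathcal T$ be a point at which $\Lambda_x(p)$ exists for a.e. $p$. Fix $\varepsilon\in(0,1)$. Let $G_j$ be the set of all $p$ such that
$$d(x,p)-d(y,p)\le\|\phi(y)-\phi(x)\|_x+\varepsilon\,d(x,y)\qquad\text{for all }y\in B(x,1/j). \tag{4.4}$$
These sets are closed and increase with $j$.

Suppose that $p\neq x$ and that $\Lambda_x(p)$ exists. Then $d(\cdot,p)$ is differentiable at $x$. Its differential is $-\Lambda_x(p)/d(x,p)$, which has norm $1$. So $p\in G_j$ for large $j$. Also $\mathfrak m(\{x\})=0$, because $\vartheta(x)<\infty$. Thus $\bigcup_jG_j$ has full measure.

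Apply Lemma 4.1. For all $y$ close to $x$, inequalities (4.1) and (4.4) give
$$\|\phi(y)-\phi(x)\|_x\ge(1-3\varepsilon)\,d(x,y).$$
Since $\varepsilon$ is arbitrary, (3.1) follows. $\square$

## 5. Proof of Theorem A

### 5.1. Bi-Lipschitz pieces

**Lemma 5.1.** *Let $\Phi:X\to\mathbb R^k$ be Lipschitz. Let $E$ be a Borel set such that*
$$\liminf_{y\to x}\frac{|\Phi(y)-\Phi(x)|}{d(x,y)}>0\qquad\text{for a.e. }x\in E.$$
*Then, up to a null set, $E$ is a countable union of compact sets on which $\Phi$ is bi-Lipschitz.*

*Proof.* Let $F_j$ be the set of $x$ such that $|\Phi(y)-\Phi(x)|\ge d(x,y)/j$ whenever $d(x,y)<1/j$. These sets are closed and cover almost all of $E$. The map $\Phi$ is bi-Lipschitz on every subset of $F_j$ of diameter less than $1/j$. Separability and inner regularity conclude the proof. $\square$

By Lemma 2.3, $\mathfrak m(\mathcal T)>0$. Take any chart with $\mathfrak m(U\cap\mathcal T)>0$. By Proposition 3.2 and Lemma 5.1, almost all of $U\cap\mathcal T$ is a countable union of compact sets $E$ of positive measure on which $\phi$ is bi-Lipschitz.

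We claim that $k=N$. For such a set, $\mathcal H^N(E)>0$ by Lemma 2.3. Since $\phi(E)\subset\mathbb R^k$, this gives $N\le k$. On the other hand, Theorem 2.5 gives $\mathcal L^k(\phi(E))>0$, so $\mathcal H^k(E)>0$. As $\mathcal H^N$ is $\sigma$-finite, we get $k\le N$.

Thus $N$ is an integer. Letting the chart vary and using Lemma 2.3, we obtain statement 1 and the first part of statement 2.

### 5.2. Blow-up

For $x\in U$, put $\phi_t=(\phi-\phi(x))/t$.

**Proposition 5.2.** *For a.e. $x\in U\cap\mathcal T$ and every $r>0$, as $t\to0$,*
$$\sup_{y,z\in B(x,tr)}\Big|\,\|\phi_t(y)-\phi_t(z)\|_x-\frac{d(y,z)}t\Big|\longrightarrow0, \tag{5.1}$$
$$(\phi_t)_*\big(t^{-N}\mathfrak m|_{B(x,tr)}\big)\longrightarrow\vartheta(x)\,\mathcal H^N_x|_{r\mathbb B_x}\quad\text{in total variation}. \tag{5.2}$$

*Proof.* By the theorems of Lusin and Egorov, we may choose the compact sets $E$ above so that $y\mapsto\|\cdot\|_y$ is continuous on $E$ and the limit (3.1) is uniform on $E$. Consequently, for every $x\in E$,
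$$\frac{\|\phi(y)-\phi(z)\|_x}{d(y,z)}\longrightarrow1\qquad\text{as }y,z\to x\text{ in }E,\ y\ne z. \tag{5.3}$$

Write $\phi_*(\mathfrak m|_E)=g\,\mathcal L^N$. Almost every $x\in E$ is a density point of $E$ such that $\phi(x)$ is a Lebesgue point of $g$. Fix such an $x$.

Suppose that $y\in B(x,s)$ and that $B(y,\delta s)$ misses $E$, with $\delta<1$. Then (2.1) gives
$$\mathfrak m(B(x,2s)\setminus E)\ge a(3s)\,(\delta/3)^N\,\mathfrak m(B(x,2s)).$$
For fixed $\delta$ and small $s$ this is impossible. So every point of $B(x,s)$ is within $o(s)$ of $E$. As $\phi$ is Lipschitz, (5.1) follows from (5.3).

Next, $t^{-N}\mathfrak m(B(x,tr)\setminus E)\to0$. The measure $(\phi_t)_*(t^{-N}\mathfrak m|_E)$ has density $g(\phi(x)+tv)$, which tends to $g(\phi(x))$ in $L^1_{\rm loc}$. By (3.1) and the bi-Lipschitz property of $\phi|_E$,
$$\phi_t(E)\cap(r-o(1))\mathbb B_x\ \subset\ \phi_t(E\cap B(x,tr))\ \subset\ (r+o(1))\mathbb B_x.$$
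Hence the left side of (5.2) converges in total variation to $g(\phi(x))\,\mathcal L^N|_{r\mathbb B_x}$. Comparing total masses, we find
$$g(\phi(x))\,\mathcal L^N(\mathbb B_x)=\omega_N\vartheta(x). \tag{5.4}$$
Since $\mathcal H^N_x=\omega_N\mathcal L^N/\mathcal L^N(\mathbb B_x)$, this is (5.2). $\square$

By (5.2), the image $\phi_t(B(x,tr))$ becomes dense in $r\mathbb B_x$. Together with (5.1), this shows that the maps $\phi_t$ realize the convergence in statement 3.

Finally, by (5.3), the map $\phi:E\to(\mathbb R^N,\|\cdot\|_x)$ is bi-Lipschitz near $x$ with constants arbitrarily close to $1$. So $\phi_*(\mathcal H^N|_E)$ has density $\omega_N/\mathcal L^N(\mathbb B_x)$ at $\phi(x)$, for a.e. $x\in E$. Comparing with (5.4) gives $\mathfrak m|_E=\vartheta\,\mathcal H^N|_E$. This completes statement 2 and the proof of Theorem A. $\square$

## 6. Proof of Theorem B

There is nothing to prove if $\mathfrak m(\mathcal T)=0$. Otherwise, fix $x\in U\cap\mathcal T$ satisfying Lemma 3.1 and Propositions 3.2 and 5.2. Let $\Pi$ be the measure given by (C) for $B(x,r)$. For a geodesic $\gamma$ from $x$, of length $\ell$ and with endpoint $p$, set
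$$\lambda(\gamma)=\Lambda_x(p),\qquad v_t(\gamma)=\phi_t(\gamma(t)).$$

Along $\gamma$, the cost satisfies
$$c_p(\gamma(t))-c_p(x)=(t-t^2/2)\,\ell^2.$$
For $\Pi$-a.e. $\gamma$, differentiability of $c_p$ therefore gives $\langle\lambda,v_t\rangle\to\ell^2$. Moreover $\|\lambda\|_x^*=\ell$, and $\|v_t\|_x\to\ell$ by (3.1). Hence $F(\lambda,v_t)\to0$, where
$$F(\lambda,v)=\tfrac12(\|\lambda\|_x^*)^2+\tfrac12\|v\|_x^2-\langle\lambda,v\rangle\ge0.$$

The measures $(\lambda,v_t)_*\Pi$ are supported in a fixed compact set. Let $\mu$ be a weak limit along some sequence $t\to0$. It has three properties:

- By dominated convergence, it is concentrated on $\{F=0\}$, the graph of the subdifferential of $\frac12\|\cdot\|_x^2$.
- Its first marginal is $(\Lambda_x)_*(\mathfrak m|_{B(x,r)})$.
- By (C) and (5.2), its second marginal is at most $a(r)^{-1}\vartheta(x)\,\mathcal H^N_x|_{r\mathbb B_x}$.

The second marginal is absolutely continuous, so $\lambda=\mathsf L_x(v)$ for $\mu$-a.e. $(\lambda,v)$. The inequality in Theorem B follows.

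The difference between the two sides of that inequality is a non-negative measure. Its total mass is
$$\vartheta(x)\,\omega_Nr^N-a(r)\,\mathfrak m(B(x,r))=o(r^N).$$
Since $\mathsf L_x$ is homogeneous of degree one, the mass that the right side gives to a cone is proportional to $r^N$. Dividing by $\mathfrak m(B(x,r))$ yields the limit. $\square$

### 6.1. Proof of Corollary 3.3

Let $w\ne0$. The derivative of $\frac12\|\cdot\|_x^2$ in the direction $w$ cannot vanish almost everywhere, since this function is not constant on $\mathbb Rw$. Apply Theorem B to the cone $\{\lambda:\langle\lambda,w\rangle\ne0\}$. It shows that $(\Lambda_x)_*\mathfrak m$ is not concentrated on any hyperplane.

Choose the points $p_i$ one at a time. It follows that $\Lambda_x(p_1),\dots,\Lambda_x(p_N)$ are independent for a set of $N$-tuples of positive measure.

Let $E\subset U\cap\mathcal T$ have positive measure. By Fubini's theorem, a single tuple has this property for all $x$ in a subset of $E$ of positive measure. At these points, $\Phi=(d(\cdot,p_i))_{i=1}^N$ has an invertible differential. By (3.1), Lemma 5.1 applies to $\Phi$ on that subset. An exhaustion argument finishes the proof. $\square$

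## 7. Proof of Theorem C

For $s>0$, let $h^s(E)$ be the infimum of $\sum r_i^s$ over all countable covers of $E$ by balls of radii $r_i$. It has the same null sets as $\mathcal H^s$. The next lemma is a form of the classical density estimate for Hausdorff content.

**Lemma 7.1.** *If $\mathcal H^s(X)>0$, there are balls of arbitrarily small radius $r$ with $h^s(B(x,r))\ge r^s/2$.*

*Proof.* Otherwise every sufficiently small ball, of radius $r$, has a cover with $\sum r_i^s<r^s/2$. All the radii $r_i$ are smaller than $r$, so the construction can be iterated. This gives $h^s(B(x,r))=0$. By separability, $\mathcal H^s(X)=0$. $\square$

Suppose that Theorem C fails for some non-integer $N$. Then there are $\mathsf{MCP}(K_j,N)$ spaces $X_j$ and numbers $s_j\to N$ with $\mathcal H^{s_j}(X_j)>0$. Rescale a sufficiently small ball given by Lemma 7.1 to unit radius and unit measure. We obtain pointed spaces $(Y_j,y_j)$ satisfying (C) with $\kappa=1$ and
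$$h^{s_j}(B(y_j,1))\ge1/2. \tag{7.1}$$
By Lemma 2.2, a subsequence converges to a pointed space $(Y,y)$ satisfying (C).

We claim that $\mathcal H^N(Y)>0$. If not, the compact ball $B(y,1)$ is covered by finitely many open balls whose radii satisfy $\sum(3r_i)^N<1/2$. For large $j$, the ball $B(y_j,1)$ is then covered by corresponding balls of radii $3r_i$. Since the sum is finite and $s_j\to N$, this contradicts (7.1).

Theorem A, which was proved under (C), now applies to $Y$. It shows that $N$ is an integer, a contradiction. $\square$

### 7.1. Proof of Corollary 3.4

By Theorem A, the density of $X_j$ equals $1$ almost everywhere. So (2.3) gives
$$a(r)\,\mathcal H^N(B(y,r))\le\omega_Nr^N$$
for all $r$ and a dense set of centers $y$. The bound extends to every center, because $B(y,r)\subset B(y',r+d(y,y'))$ and $a$ is continuous.

Lemma 2.2 therefore provides a convergent subsequence, and the same bound holds for the limit measure. In the limit space $\vartheta\le1$ everywhere, so $\mathcal T$ is the whole space. The limit measure is non-zero and has no atoms. Lemma 2.3 and Theorem A give the conclusion. $\square$

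# Part III. Appendix

## A. Poincaré inequality and stability (Lemma 2.2)

*Statement 1.* Let $g$ be an upper gradient of $f$. Let $B=B(x,r)$, and take $\Pi$ as in (C). Since $(e_t)_*\Pi$ is concentrated on $B$, Hölder's inequality gives
$$\int_B|f-f(x)|\,d\mathfrak m\le r\int_0^1\!\!\int g(\gamma(t))\,d\Pi\,dt\le r\,\mathfrak m(B)^{1-1/q}\Big(\frac1{a(r)}\int_Bg^q\,d\mathfrak m\Big)^{1/q}\int_0^1t^{-N/q}\,dt.$$
The last integral is finite for $q>N$. Replacing $f(x)$ by the mean of $f$ on $B$ costs at most a factor $2$.

*Statement 2.* By (2.1) and Gromov's compactness theorem, a subsequence converges inside a common proper metric space. The limit is geodes and its measure has full support.

Let $x_j\to x$, and first take $r$ such that the sphere of radius $r$ about $x$ is null. The measures $\Pi_j$ for $B(x_j,r)$ have bounded mass. They live on a fixed compact set of $r$-Lipschitz curves. Any weak limit is concentrated on geodesics from $x$ and satisfies both conditions in (C).

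For general $r$, choose such radii $r'\downarrow r$. Restrict the corresponding measures to $e_1^{-1}(B(x,r))$, and pass to the limit again, using the continuity of $a$. $\square$

## B. Measurability of the initial covector (Lemma 3.1)

For fixed $\xi$, the function
$$D_\xi(x,p)=\operatorname{Lip}\big(c_p-\langle\xi,\phi\rangle\big)(x)$$
is Borel in $(x,p)$. Indeed, the upper limit defining it can be computed on a countable dense set.

For $x\in U$, the function $c_p$ is differentiable at $x$ exactly when $\inf_{\xi\in\mathbb Q^k}D_\xi(x,p)=0$. To see this, note that $\|\xi-\xi'\|_x^*\le D_\xi+D_{\xi'}$, so a minimizing sequence converges to the differential. In that case $D_\xi(x,p)=\|\Lambda_x(p)-\xi\|^*_x$. Hence $\Lambda$ is a pointwise limit of Borel selections of rational covectors, and is Borel.

For each $p$, the function $d(\cdot,p)$ is Lipschitz, so $c_p$ is differentiable at a.e. $x\in U$. Fubini's theorem allows us to exchange the roles of $x$ and $p$.

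Finally, $\operatorname{Lip}c_p(x)=d(x,p)$. The triangle inequality gives one bound, and a geodesic from $x$ to $p$ gives the other. $\square$
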